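# The $p$-adic Gross–Zagier formula on Shimura curves at arbitrary primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $p$-adic Gross–Zagier formula for modular abelian varieties over any totally real field, with no condition on the decomposition of $p$ in the CM extension or on the conductor of the (non-exceptional) character. We treat the ordinary case, and positive slopes in the range where growth and special values determine the $p$-adic $L$-function. It follows that Disegni's formulas in higher weight and in Hida families hold without restriction at the nonsplit primes.

## 1. Introduction and statement of the main results

Perrin-Riou [PR] expressed the $p$-adic height of a Heegner point on a $p$-ordinary elliptic curve over $\mathbf Q$ as the derivative of a $p$-adic $L$-function, when $p$ splits in the CM field $E$. Still over $\mathbf Q$ and for split $p$, Kobayashi [Kob] treated supersingular primes; see [BN] for higher weights.

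Over a totally real field $F$, the ordinary split case is due to Disegni [I]. His sequel [II] addressed nonsplit primes. After its correction ([II, Appendix C]), it only covers inert primes at which the twisting character is unramified. The formulas of [U], in higher weight and in Hida families, were restricted accordingly in [U′].

We prove the formula over any totally real field, for split, inert and ramified primes and for characters of any conductor. Potentially multiplicative reduction is allowed, and so is a range of positive slopes. The new ingredient is the treatment of the local heights at $p$, which we first describe informally.

### 1.1. The main ideas in a classical context

Let $A/\mathbf Q$ be an elliptic curve with good reduction at $p$. Let $\alpha,\beta$ be its Frobenius eigenvalues, with $\operatorname{ord}_p\alpha<1$.

**The term at $p$.** Each side of the formula is the image of a $q$-expansion under a linear form on which $\mathrm U_p$ acts by $\alpha$. The contributions of the primes other than $p$ match. What remains is a series of local heights, with coefficients of the shape
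$$a_s=\langle \mathrm U_p^s z,D\rangle_p$$
for CM divisors $z,D$. One must show that $(a_s)$ has no component proportional to $\alpha^s$.

**Norms.** Earlier proofs write $a_s$ as the logarithm of a norm from the $s$-th layer $H_s$ of a local ring class tower. At a nonsplit prime this does not make $a_s$ small, since the norms from $H_s$ to $\mathbf Q_p$ contain an open subgroup independent of $s$.

In this connection, [II, Lemma 4.4.3] identifies the norms of units in a totally ramified abelian extension $H_s/H_0$ of degree $q^s$ with the $q^s$-th powers. The first group has index $q^s$, whereas the second has index at least $q^{s[H_0:\mathbf Q_p]}$. That lemma is still used after the correction. We therefore use none of the results of [II] on local heights at $p$.

**Green functions.** We study instead the function $g=\langle-,D\rangle_p$, whose differential is meromorphic with poles on $D$. For a suitable level structure, $D$ avoids a neighbourhood of one Igusa component, while $\mathrm U_p^sz$ enters it. There $\mathrm U_p$ is the trace of a lift of Frobenius. The class of $dg$ is the sum of a logarithmic class and of a class on which $\mathrm U_p=\beta$.

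Hence a polynomial in $\mathrm U_p$, not vanishing at $\alpha$, turns $g$ into an overconvergent function. On such functions $\mathrm U_p$ is compact with slopes at least $1$, as in Coleman's proof of classicality [Col]. So $a_s$ need not tend to zero, but it has an asymptotic expansion in which $\alpha^s$ does not occur.

### 1.2. Statement

We fix an isomorphism $\mathbf C\cong\mathbf C_p$, and write $|\cdot|_p$ for the $p$-adic absolute value. Reciprocity maps send uniformisers to geometric Frobenii.

**Heegner points.** Let $F$ be a totally real field with adèles $\mathbf A$. Let $E/F$ be a CM extension, with norm $\mathrm N$ and quadratic character $\eta$. Let $A/F$ be a simple modular abelian variety of $\mathrm{GL}_2$-type, and fix an embedding of $M=\mathrm{End}^0(A)$ in $\mathbf C_p$. Let $\sigma$ be the associated cuspidal representation of $\mathrm{GL}_2(\mathbf A)$, with central character $\omega$. Let $\chi$ be a finite-order Hecke character of $E$ with
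$$\omega\cdot\chi|_{\mathbf A^\times}=1,\qquad \varepsilon(A_E\otimes\chi)=-1 .$$

By Tunnell and Saito, there is a unique totally definite incoherent quaternion algebra $\mathbf B\supset E_{\mathbf A}$ such that the transfer $\pi$ of $\sigma$ to $\mathbf B^\times$ satisfies $\dim\mathrm{Hom}_{E_{\mathbf A}^\times}(\pi\otimes\chi,\mathbf C_p)=1$. If $X_U$ are its Shimura curves and $J_U$ their Jacobians, then $\pi=\varinjlim \mathrm{Hom}^0(J_U,A)\otimes_M\mathbf C_p$.

Choose a point of $\varprojlim X_U$ fixed by $E^\times$, and let $[x]$ be its translate by $x\in\mathbf B^{\infty\times}$. As in [I], canonical models are normalised so that $\mathrm{rec}(t)[x]=[tx]$. Let $t_\chi$ be the average of $\chi(t)[t]$ over $E^\times\backslash E^\times_{\mathbf A^\infty}$, and let $t_\chi^0$ be its degree-zero modification by the Hodge class. For $f_1\in\pi$ and $f_2\in\pi^\vee$, put
$$P(f_1,\chi)=f_1(t^0_\chi),\qquad P^\vee(f_2,\chi^{-1})=f_2(t^0_{\chi^{-1}}).$$

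Set $\mathscr L=\prod_v\mathscr L_v$, where
$$\mathscr L_v(\chi',s)=\frac{\zeta_{F,v}(2)\,L(1/2+s,\sigma_{E,v}\otimes\chi'_v)}{L(1,\eta_v)\,L(1,\sigma_v,\mathrm{ad})},$$
and
$$Q(f_1,f_2)=\prod_v\mathscr L_v(\chi,0)^{-1}\int_{E_v^\times/F_v^\times}\chi_v(t)\,(\pi_v(t)f_{1,v},f_{2,v})_v\,dt_v .$$
Here $\prod dt_v$ gives volume $1$ to $E^\times\backslash E_{\mathbf A}^\times/\mathbf A^\times$, and the duality is that of [YZZ, §1.2.2]. With heights normalised over $F$, the formula of Yuan–Zhang–Zhang reads
$$\langle P(f_1,\chi),P^\vee(f_2,\chi^{-1})\rangle_{\rm NT}=\tfrac12\,\mathscr L'(\chi,0)\,Q(f_1,f_2).\tag{1.1}$$

**Refinements.** A *refinement* is a collection $\alpha=(\alpha_v)_{v|p}$ of characters of $F_v^\times$ such that $\sigma_v$ is a quotient of the normalised induction
$$\mathrm{Ind}(\beta_v|\cdot|_v^{1/2},\alpha_v|\cdot|_v^{1/2}),\qquad \beta_v:=\omega_v\alpha_v^{-1}|\cdot|_v^{-1}.$$
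Let $\varpi_v$ be a uniformiser and $q_v$ the residue cardinality. The complex absolute value of $\alpha_v(\varpi_v)$ is $q_v^{1/2}$ if $A$ has potentially good reduction at $v$, and $1$ otherwise.

Put $d_v=1$ if $v$ splits in $E$ and $d_v=2$ if not, and set
$$h_v=\operatorname{ord}_p\alpha_v(p),\qquad h=\sum_{v|p}d_vh_v .$$
The ordinary case is $h=0$. We assume throughout that:

- $\alpha$ is *non-critical*: $h_v<1$ for all $v|p$;
- $\chi$ is *not exceptional*: $\chi_w\cdot\alpha_v\circ\mathrm N\neq1$ for all $w|v|p$.

The second condition implies that $\mathbf B_v$ is split for $v|p$. It is equivalent to $e_p(\chi)\ne0$, where
$$e_p(\chi')=\prod_{v|p}L(1/2,\sigma_{E,v}\otimes\chi_v')^{-1}\prod_{w|v}\gamma(1,\chi'_w\cdot\alpha_v\circ\mathrm N,\psi_v\circ\mathrm{Tr})^{-1}.$$
Here $\gamma$ is Tate's gamma factor and $\psi$ is the standard character of $F\backslash\mathbf A$.

**$p$-adic heights.** Let $\tau\colon F\to\mathbf C_p$ induce $v$. The plane $H^1_{\rm dR}(A/F)\otimes_{M\otimes F,\tau}\mathbf C_p$ underlies a Weil–Deligne representation, with characters $(\alpha_v|\cdot|_v)^{-1}$ and $(\beta_v|\cdot|_v)^{-1}$. Let $W_\tau$ be the eigenspace of the second one.

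By weak admissibility, a rank-one subobject with this character coincides with the Hodge line for at most $h_v$ embeddings $\tau$, hence for none. As Frobenius is semisimple, it follows as in [CE] that $\alpha_v\ne\beta_v$. Thus $W_\tau$ is a line complementary to the Hodge line.

Let $\ell\colon F^\times\backslash\mathbf A^\times\to\mathbf C_p$ be a continuous homomorphism. We denote by $\langle\ ,\ \rangle=\langle\ ,\ \rangle_{\ell,\alpha}$ the height pairing of [Nek] attached to $\ell$ and the $W_\tau$. It is normalised over $F$, with the sign specified in §3.1. In the ordinary case it is the canonical pairing of [I].

**The $p$-adic $L$-function.** Let $\Gamma$ be the Galois group of the maximal abelian extension of $E$ unramified outside $p$. A function on $\Gamma$ has *level* $\mathfrak n$ if it factors through the ray class group modulo $\mathfrak n$.

Choose a set $\Sigma$ consisting of one place of $E$ above each $v|p$, and let $\mathfrak p$ be the $\Sigma$-part of $p\mathscr O_E$. Let $\lambda\colon\Gamma\to\mathbf C_p$ be the homomorphism equal to $\sum_{w\in\Sigma}d_v^{-1}\ell_v\circ\mathrm N_{E_w/F_v}$ on $\mathscr O_{E,p}^\times$. Then
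$$\lambda|_{\mathbf A^\times}=\ell,\qquad\lambda+\lambda^c=\ell\circ\mathrm N .$$
Let $\lambda_n$ be a function of level $\mathfrak p^n$ obtained by sampling $\lambda$ once in each ray class, and let $\lambda_n^c$ be its conjugate.

**Theorem A.** *There exist $R\in\mathbf C_p[\Gamma]$ with $R(\mathbf 1)=1$, a constant $C$, and a linear form $\mu$ on the locally constant functions on $\Gamma$, such that*
$$\mu(\xi)=R(\xi)\,e_p(\chi\xi)\,\mathscr L(\chi\xi,0)\quad\text{for all finite-order characters }\xi,\tag{1.2}$$
$$|\mu(\Phi)|_p\le C\,|\alpha(\mathrm N\mathfrak n)|_p^{-1}\sup|\Phi|_p\quad\text{for all }\Phi\text{ of level }\mathfrak n.\tag{1.3}$$
*If $h<1$, then*
$$\mathscr L_p(\ell,s):=R(e^{s\ell\circ\mathrm N})^{-1}\lim_{n\to\infty}\mu(e^{s\lambda_n+s\lambda_n^c})$$
*is an analytic function near $s=0$, independent of the pair $(R,\mu)$.*

If $h=0$, then $\mu$ is a measure and $\mathscr L_p$ is the function of [I, II], up to a constant which also multiplies $e_p$. Using the two directions $\lambda,\lambda^c$ in positive slope is an idea of Kobayashi.

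**The $p$-adic Gross–Zagier formula.** The following is our main result.

**Theorem B.** *Suppose that $\chi$ is not exceptional and that $h<1$; the latter holds if $A$ is ordinary. Then for all $f_1\in\pi$ and $f_2\in\pi^\vee$,*
$$\langle P(f_1,\chi),P^\vee(f_2,\chi^{-1})\rangle_{\ell,\alpha}=\tfrac12\,e_p(\chi)^{-1}\,\mathscr L_p'(\ell,0)\,Q(f_1,f_2).$$

For $h=0$ this is the identity of [II, Theorem 2.2.1], whose derivative $\mathrm d_F$ is half of ours. The factor $1/2$ disappears if heights are normalised over $E$. A non-ordinary example is an elliptic curve over $F$ that is supersingular at one place $v$, split in $E$ with $F_v=\mathbf Q_p$, and ordinary at the other places above $p$.

*Remark 1.2.1 (the bound on the slope).* Assume Leopoldt's conjecture for $F$. If $h\ge1$, interpolation and growth no longer determine the derivative.

Indeed, let $\partial$ be differentiation at $1\in\Gamma$ along a vector of trace $1$ in $F_v\subset E_p$. By Leopoldt's conjecture it is independent of $v$. It kills locally constant functions, but not $\ell\circ\mathrm N$ for $\ell\neq0$. On functions analytic on the classes modulo $\mathfrak n$, Cauchy's inequality bounds its norm by a constant times
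$$\min_v\max_{w|v}|\mathfrak n_w|_p^{-1}\le|\alpha(\mathrm N\mathfrak n)|_p^{-1}.$$
So it may be added to any locally analytic distribution satisfying (1.2) and the analytic form of (1.3).

For every non-critical $\alpha$, we do prove that the height is computed by the derivative of the Rankin–Selberg kernel (Theorem 3.2.1). We do not construct a $p$-adic $L$-function when $h\ge1$.

**Higher weights and Hida families.** In the next statement the notation is that of [U, §1.2].

**Theorem C.** *Let $\Pi=\pi\otimes\chi$ be an ordinary, locally distinguished, non-exceptional automorphic representation of any cohomological weight. With no further condition at $p$,*
$$\frac{h_V(P_\Pi(f_1),P_{\Pi^\vee}(f_2))}{(f_3,f_4)_\Pi}=e_{p\infty}(V_{(\pi,\chi)})^{-1}\,\mathscr L_p'(V_{(\pi,\chi)},0)\,Q\Big(\frac{f_1\otimes f_2}{f_3\otimes f_4}\Big).$$
*The universal formula* [U, Theorem D] *also holds as originally stated.*

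*Proof.* The deduction is Disegni's. In [U], both statements are obtained by $p$-adic analytic continuation from the original form of [II, Theorem B], that is, from the ordinary potentially crystalline case of trivial weight with $\chi_p$ sufficiently ramified. The restriction in [U′] comes from the weakening of this input. Theorem B supplies the input in full. ∎

### 1.3. Organisation of the paper

In §2 we construct the analytic kernel and prove Theorem A. In §3 we reduce Theorem B to an estimate for local heights at $p$. These two sections follow the plan of [I], with different data at $p$, and take their constants directly from [YZZ]. The estimate is proved in §4. An appendix evaluates the local integrals.

## 2. The $p$-adic $L$-function

### 2.1. Notation and setup

**Weil representation.** Let $q$ be the reduced norm, and write $x=x_1+x_2$ along the orthogonal decomposition $\mathbf B=E_{\mathbf A}\oplus\mathbf V_2$. In $\mathrm{GL}_2$, let $n(b)$ and $n^-(b)$ be the upper and lower unipotent matrices. Let $\mathsf B\supset\mathsf N$ be the upper triangular Borel subgroup and its unipotent radical, and let $\mathsf w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

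The Weil representation $r$ of [YZZ, §2.1] acts on Schwartz functions on $\mathbf B\times\mathbf A^\times$ by
$$r(n(b))\phi(x,u)=\psi(buq(x))\phi(x,u),\qquad r(\mathrm{diag}(a,d))\phi(x,u)=|a/d|\,\phi(ax,u/ad),$$
with $\mathsf w$ acting by the Fourier transform for $uq$. For $t\in E_{\mathbf A}^\times$, we have $r(t,1)\phi(x,u)=\phi(t^{-1}x,q(t)u)$.

**The kernel of Yuan–Zhang–Zhang.** Let $\phi$ be bi-invariant under $U$, and let $\mu_U=F^\times\cap U$. Define $I(s,g)$ to be the average over $t\in E^\times\backslash E_{\mathbf A^\infty}^\times$ of
$$\chi(t)\sum_{\gamma\in(\mathsf B\cap\mathrm{SL}_2)(F)\backslash\mathrm{SL}_2(F)}\delta(\gamma g)^s\sum_{u\in\mu_U^2\backslash F^\times}\ \sum_{x_1\in E}r(\gamma g)r(t,1)\phi(x_1,u).\tag{2.1}$$
Here $\delta$ is the spherical function equal to $|a/d|^{1/2}$ on $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$.

Let $\varphi\in\sigma$ have $\psi^{-1}$-Whittaker function $\prod W_{\varphi,v}$, and let $\mathbf f\in\pi\otimes\pi^\vee$ be the Shimizu lift of $\phi\otimes\varphi$. Waldspurger's computation ([YZZ, Chapter 2]) gives, for a suitable normalisation of the bilinear Petersson product, $(I(s),\varphi)=\prod_vP_v(s)$. Here
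$$P_v(s)=\int_{F_v^\times\mathsf N\backslash\mathrm{GL}_2(F_v)}W_{\varphi,v}(g)\,\delta(g)^s\int_{E_v^\times}\chi(t)\,r(g)\phi_v(t^{-1},q(t))\,d^\times t\,dg,\tag{2.2}$$
and
$$\prod_v\frac{L(1,\eta_v)\,P_v(0)}{L(1/2,\sigma_{E,v}\otimes\chi_v)}=2L(1,\eta)\,Q(\mathbf f).\tag{2.3}$$

**Data away from $p$.** We choose $\phi^p$ and $U^p$ satisfying [YZZ, Assumptions 5.2–5.6] away from $p$. These involve a finite set $S_1$ of nonsplit places and two split places $v_1,v_2$, all prime to $p$. In particular $\phi_\infty$ is standard, and $r(g)\phi_{v_i}(0,u)$ vanishes identically for $i=1,2$.

By [I, Lemma 6.1.6], we may choose these data and $\varphi^p$ so that $P_v(0)\ne0$ for all $v\nmid p$. Let $S$ be a finite set containing $S_1$, $v_1$, $v_2$ and the places above $p\infty$, outside which all data are unramified.

**Data at $p$.** Let $v|p$ and $x^\circ=\mathrm{diag}(0,1)$. Identify $\mathbf B_v$ with $M_2(F_v)$ so that $\mathscr O_{E,v}\subset M_2(\mathscr O_v)$ and $q(x_1^\circ)\neq0$. The last condition is open and nonempty on rank-one idempotents, so it is achieved by a conjugation in $\mathrm{GL}_2(\mathscr O_v)$. It implies that $q(x_2^\circ)\ne0$ and that neither coordinate axis of $F_v^2$ is $E_v$-stable.

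Adapting a choice made in [II], put
$$U_v=1+\varpi_v^kM_2(\mathscr O_v),\qquad\phi_v(x,u)=\mathbf 1_{x^\circ+\varpi_v^kM_2(\mathscr O_v)}(x)\,\mathbf 1_{1+\varpi_v^k\mathscr O_v}(u).$$
We take $k$ so large that:

- (a) $\alpha_v$ and $\beta_v$ are trivial on $1+\varpi_v^k\mathscr O_v$, and $\chi_v$ is trivial on $U_v\cap E_v^\times$;
- (b) on the support of $\phi_v$, we have $q(x_1)q(x_2)\ne0$, and $\chi_v(x_1)\alpha_v(q(x_1))$ is constant;
- (c) no $E_v$-stable line is congruent to a coordinate axis modulo $\varpi_v^k$.

**Modular forms and $q$-expansions.** Let $B^+=\prod_{v|p}B_v^+$, where $B_v^+=\mathscr O_v-\{0\}$. Fix a sufficiently small tame level, maximal outside $S$, and a sufficiently large power $b_0$ of $p$.

For $b\in B^+$, let $\mathbf M(b)$ be the space of holomorphic Hilbert modular forms of parallel weight $2$, central character $\omega^{-1}$ and this tame level, with the following invariance at each $v|p$. They are fixed by the matrices of $\mathrm{GL}_2(\mathscr O_v)$ with diagonal entries $\equiv1\bmod\varpi_v^k$ and lower left entry divisible by $b_0b$.

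If $W_G$ is the finite Whittaker function of $G\in\mathbf M(b)$, put $a_G(y)=\omega(y)|y|^{-1}W_G(\mathrm{diag}(y,1))$. By a *$q$-expansion* we mean any function on
$$Y=\{y\in F_+^\times\mathbf A^{S_1\infty\times}:\ v(y)\ge0\text{ for }v\notin S,\quad v(y)\ge k\text{ for }v|p\}.$$
For $b\in B^+$ and $v\notin S$, define
$$(\mathrm U_ba)(y)=a(by),\qquad(\mathrm T_va)(y)=a(\varpi_vy)+q_v\omega(\varpi_v)a(y/\varpi_v),$$
omitting the last term if $v(y)=0$. On modular forms these are the usual Hecke operators, multiplied by $\omega(b)$ and $\omega(\varpi_v)$. In particular $\mathrm U_b\mathbf M(bb')\subset\mathbf M(b')$.

**The $p$-adic Petersson product.** For $v|p$, take the vector of the induced representation that is supported on $\mathsf B\,n^-(\varpi_v^n\mathscr O_v)$ and equals $\mathrm{vol}(\varpi_v^n\mathscr O_v)^{-1}$ on $n^-(\varpi_v^n\mathscr O_v)$. Let $\varphi_{v,n}$ be its image in $\sigma_v$.

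Realise $\sigma_v^\vee$ in the dual induced representation. For large $n$, pairing a given vector with $\varphi_{v,n}$ is evaluation at $1$. Hence
$$\Lambda(G):=(G,\varphi^p\varphi_{p,n})\qquad(n\gg0)$$
is well defined on $\bigcup_b\mathbf M(b)$, and $\Lambda\circ\mathrm U_b=\alpha(b)\Lambda$. It is also an eigenvector for the $\mathrm T_v$, with the eigenvalues of $\pi$. We write $\alpha(\mathrm T)$ for the eigenvalue of any polynomial $\mathrm T$ in these operators. From now on $\mathbf f$ is the Shimizu lift of $\phi\otimes\varphi^p\varphi_{p,n}$, for a fixed large $n$.

The group $F_+^\times\mathbf A^{S_1\infty\times}$ is dense in $\mathbf A^{\infty\times}$. So a form whose coefficients vanish on $Y$ is killed by some $\mathrm U_b$, hence by $\Lambda$. Since $\mathbf M(1)$ is finite-dimensional, $\Lambda|_{\mathbf M(1)}$ is given by a finite sum
$$\Lambda_0(a)=\sum_ic_i\,a(y_i),\qquad y_i\in Y.$$
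Therefore, as in the method of [Pan],
$$\Lambda(G)=\alpha(b)^{-1}\Lambda_0(\mathrm U_b\mathrm Ta_G)\qquad\text{if }G\in\mathbf M(b)\text{ and }\alpha(\mathrm T)=1.\tag{2.4}$$

### 2.2. Analytic kernel

Let $\xi$ be a finite-order character of $\Gamma$, and let $\nu=\xi|_{\mathbf A^\times}$. Put $\phi_\xi(x,u)=\xi_p(x_{1,p})\phi(x,u)$. Define $\delta_\nu=\prod_{v\nmid\infty}\delta_{\nu,v}$ as follows:

- if $v\nmid p$, it is the spherical function equal to $\nu_v(d)^{-1}$ on $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$;
- if $v|p$, it is $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\nu_v(c)^{-1}$.

The second definition makes sense on the relevant support. Indeed by (b), $\phi_v$ is a finite sum of products $\phi_1\otimes\phi_2$ with each $\phi_i$ supported where $q\ne0$. So $g\mapsto r(g)\phi_2(0,u)$ vanishes on $\mathsf B$, and is therefore supported on $\mathsf B\,\mathsf w\,n(\Omega)$ for a compact $\Omega\subset F_v$.

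Replace $(\chi,\phi,\delta^s)$ by $(\chi\xi,\phi_\xi,\delta_\nu)$ in (2.1), summing the weight-one Eisenstein series by analytic continuation. Let $\mathscr I(\xi)$ be the result, multiplied by $L^S(1,\eta\nu)/L^S(1,\eta)$. Let $P_v(\xi)$ be (2.2) after the same replacement. Finally, put
$$c_\sigma=L(1,\eta)L(1,\sigma,\mathrm{ad})/\zeta_F(2).$$

**Proposition 2.2.1.**

1. *For each $y\in Y$ there is $\mathscr I_y\in\mathbf C_p[\Gamma]$ with $\mathscr I_y(\xi)=a_{\mathscr I(\xi)}(y)$ for all $\xi$. The coefficients of $\mathscr I_y$ are bounded uniformly in $y$.*
2. *If $\xi$ has level $\mathfrak n$, then $\mathscr I(\xi)\in\mathbf M(\mathrm N\mathfrak n)$.*
3. *We have $Q(\mathbf f)\ne0$. There are $R,R_1\in\mathbf C_p[\Gamma]$ with $R(\mathbf 1)=R_1(\mathbf 1)=1$ such that*
$$R_1(\xi)\,\Lambda(\mathscr I(\xi))=\frac{2c_\sigma Q(\mathbf f)}{e_p(\chi)}\,R(\xi)\,e_p(\chi\xi)\,\mathscr L(\chi\xi,0).$$

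*Proof.* (1) The kernel is a finite sum of products of a theta series and an Eisenstein series, both of weight one. The local Whittaker functions of the latter are
$$W_v(c,u;\nu)=\int_{F_v}\delta_{\nu,v}(\mathsf wn(x))\,r(\mathsf wn(x))\phi_{2,v}(0,u)\,\psi_v(-cx)\,dx,$$
which we multiply by $L(1,\eta_v\nu_v)$ if $v\notin S$.

- If $v\notin S$, then $W_v=\mathbf 1_{\mathscr O_v^\times}(u)\sum_{i=0}^{v(c)}\eta\nu(\varpi_v)^i$.
- If $v\in S$, $v\nmid p\infty$ and $c\ne0$, then $W_v$ is a polynomial in $\nu(\varpi_v)$. Its coefficients are sums of products of roots of unity, powers of $q_v$, and elements of a fixed finite set. So they are $p$-adically bounded.
- If $v|p$, then $W_v(c,u;\nu)=\nu_v(-1)W_v(c,u;\mathbf 1)$, and $\prod_{v|p}\nu_v(-1)=1$. Up to a Weil index, $W_v(c,u;\mathbf 1)$ is the density of the push-forward of $\phi_{2,v}$ under $uq$. It takes finitely many values and vanishes near $c=0$.

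If $g_p\in\mathsf B$, both summands of the constant term of the Eisenstein series thus have a vanishing factor at $p$. The remaining terms are holomorphic.

Up to a constant, $a_{\mathscr I(\xi)}(y)$ is then a finite sum of expressions
$$\omega\eta\nu^{-1}(y)\,\chi\xi(t)\,\phi_{1,\xi}^\infty(yx_1/t,u')\prod_{v\nmid\infty}W_v(yc,u';\nu),\tag{2.5}$$
where $u'=q(t)u/y$, and both $u$ and $c=1-uq(x_1)$ are totally positive. Part 1 follows from the ultrametric inequality.

(2) Under the centre, the factor $\nu^{-1}$ from $\delta_\nu$ cancels the factor $\nu$ from $\xi(t)$. The level away from $p$ is independent of $\xi$.

Let $v|p$. The group $n(\mathscr O_v)$ fixes both $\phi_\xi$ and $\delta_\nu$. A matrix $\mathrm{diag}(a,d)\equiv1\bmod\varpi_v^k$ multiplies them by $\nu_v(a)$ and $\nu_v(a)^{-1}$ respectively.

The Fourier transform of $\phi_{1,\xi}$ is supported in a fixed multiple of $\mathfrak n^{-1}$. So $n^-(c)$ fixes $\phi_{1,\xi}$ for $c\in b_0\mathrm N\mathfrak n$, provided $b_0$ was chosen large. It also fixes $\phi_2$, and the restriction of $\delta_\nu$ to $\mathsf B\,\mathsf w\,n(\Omega)$.

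(3) The unfolding that gives (2.2) gives $\Lambda(\mathscr I(\xi))=L^S(1,\eta\nu)L^S(1,\eta)^{-1}\prod_vP_v(\xi)$. By Lemma A.1.1 this equals
$$\frac{L(1/2,\sigma_E\otimes\chi\xi)}{L(1,\eta)}\prod_{v\in S}\frac{L(1,\eta_v)\,P_v(\xi)}{L(1/2,\sigma_{E,v}\otimes\chi_v\xi_v)}.$$
The archimedean factors are independent of $\xi$. By Proposition A.2.1, the product over $v|p$ is a nonzero constant times $e_p(\chi\xi)$. By Lemma A.1.1 and our choices, the other factors are rational functions, regular and nonzero at $\xi=\mathbf 1$. The value of the whole product at $\xi=\mathbf 1$ is (2.3). ∎

*Proof of Theorem A.* Extend $\mu_0(\xi):=\Lambda(\mathscr I(\xi))$ linearly to locally constant functions. It satisfies (1.3), by (2.4) and parts 1 and 2 of the proposition. By part 3,
$$\mu:=\frac{e_p(\chi)}{2c_\sigma Q(\mathbf f)}\,R_1*\mu_0\tag{2.6}$$
satisfies (1.2) and (1.3).

Let $\Phi_n=e^{s\lambda_n}-e^{s\lambda_{n-1}}$ for $n\ge1$, and $\Phi_0=e^{s\lambda_0}$. This function has level $\mathfrak p^n$ and norm $O(p^{-n})$, uniformly for small $s$. Since $|\alpha(\mathrm N\mathfrak p)|_p=p^{-h}$, we get
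$$|\mu(\Phi_n\Phi_m^c)|_p=O(p^{(h-1)(m+n)}).$$
So for $h<1$ the limit exists uniformly and is analytic. The same estimate shows that it is independent of the sampling.

Consequently, convolving $\mu$ with $\tilde R\in\mathbf C_p[\Gamma]$ multiplies the limit by $\tilde R(e^{s\ell\circ\mathrm N})$. Any other pair $(\tilde R,\tilde\mu)$ satisfies $\tilde R*\mu=R*\tilde\mu$ by (1.2), so it gives the same function. ∎

## 3. Structure of the proof

### 3.1. Geometric kernel

**Heights on curves.** For each $\tau$, choose a Hecke-stable complement $W_{X,\tau}$ to the holomorphic forms in $H^1_{\rm dR}(X_U)\otimes_\tau\mathbf C_p$, with $\pi$-isotypic part $\sum_{f\in\pi^U}f^*W_\tau$. The resulting height on $J_U$ is compatible with the one on $A$. By [Bes, Theorem 1.1], applied over a field of semistable reduction, it is given by the following formula of Coleman–Gross [CG].

Let $z,D$ be divisors with disjoint supports, of degree zero on each geometric component, and rational over a number field $K$. Then $\langle z,D\rangle=\sum_{v\nmid\infty}\langle z,D\rangle_v$.

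For $v\nmid p$ we have $\langle z,D\rangle_v=\ell(\varpi_v)\,m_v(z,D)$, where $-m_v\log q_v$ is the local Néron–Tate height.

For $v|p$ we have
$$\langle z,D\rangle_v=[K:F]^{-1}\sum_{\tau\colon K\to\overline{\mathbf Q}_p,\ \tau|v}g_{\tau D}(\tau z).\tag{3.1}$$
To describe $g_D$, let $\Psi$ be the logarithm of the universal vector extension of the Jacobian. It maps differentials of the third kind to $H^1_{\rm dR}$, is the identity on holomorphic forms, and commutes with correspondences. Let $\vartheta_D$ be the differential of the third kind with residue divisor $D$ and $\Psi(\vartheta_D)\in W_{X,\tau}$. Then $g_D$ is a linear combination of the abelian integral of $\vartheta_D$ and of the Néron function of $D$, with coefficients depending only on $\ell$ and $\tau$.

**Generating series.** Let $Z(x)$ be the Hecke correspondence of $UxU$, and put
$$Z_y=\sum_{x\in U\backslash\mathbf B^{\infty\times}/U}\phi^\infty(x,y/q(x))\,Z(x)=\prod_vZ_{y,v}.$$
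Let $\mathrm H$ be the linear form $f_1\otimes f_2\mapsto\langle P(f_1,\chi),P^\vee(f_2,\chi^{-1})\rangle$.

The modularity theorem and the arithmetic theta lifting of [YZZ, Chapter 3] are statements about endomorphisms of $J_U$, so they apply to our height. They give a form $Z\in\mathbf M(1)$ with
$$a_Z(y)=\langle Z_yt_\chi^0,t^0_{\chi^{-1}}\rangle,\qquad\Lambda(Z)=c_\sigma\mathrm H(\mathbf f).\tag{3.2}$$
(For Néron–Tate heights, the identity $(I'(0),\varphi)=2(Z,\varphi)$ of [YZZ] turns (2.3) and (3.2) into (1.1).)

Let $v|p$ and $v(y)\ge k$. Row and column operations show that
$$\{x\equiv x^\circ\bmod\varpi_v^k:\ \det x\in y_v(1+\varpi_v^k\mathscr O_v)\}=U_v\,\mathrm{diag}(y_v,1)\,U_v.$$
For $b\in B^+$, write $\mathrm U_b$ also for the correspondence $Z(\mathrm{diag}(b,1))$. It is multiplicative in $b$, so
$$Z_{y,v}=\mathrm U_{y_v},\qquad Z_{by}=\mathrm U_bZ_y.\tag{3.3}$$

### 3.2. Kernel identity

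Let $\mathscr I'$ be the $q$-expansion $y\mapsto\mathscr I_y(\lambda)$, and let $b_n=(p^{d_vn})_{v|p}$, a generator of $\mathrm N\mathfrak p^n$.

**Theorem 3.2.1 (Kernel identity).** *Let $\alpha$ be non-critical and $\chi$ not exceptional. There is a Hecke operator $\mathrm T$ with $\alpha(\mathrm T)=1$ such that*
$$\lim_{n\to\infty}\alpha(b_n)^{-1}\Lambda_0(\mathrm U_{b_n}\mathrm T\mathscr I')=2c_\sigma\mathrm H(\mathbf f).$$

**Lemma 3.2.2.** *Theorem 3.2.1 implies Theorem B.*

*Proof.* By Proposition 2.2.1(1), $\mathscr I_y(\lambda)-\mathscr I_y(\lambda_n)$ has absolute value $O(p^{-n})$, uniformly in $y$. By (2.4), the $n$-th term of the limit therefore differs from $\mu_0(\lambda_n)$ by $O(p^{(h-1)n})$. So $\mu_0(\lambda_n)\to2c_\sigma\mathrm H(\mathbf f)$, and the same holds for $\lambda^c$.

The root number gives $\mu_0(\mathbf 1)=0$, so $R$ and $R_1$ do not affect the derivative. By (2.6),
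$$\mathscr L_p'(\ell,0)=\lim_n\mu(\lambda_n+\lambda_n^c)=2e_p(\chi)\,\mathrm H(\mathbf f)/Q(\mathbf f).$$
By multiplicity one, $\mathrm H$ is a multiple of $Q$. This gives Theorem B. ∎

### 3.3. Decomposition of the kernels and comparison

The vanishing of $r(g)\phi_{v_i}(0,u)$ implies that $\phi_{v_i}$ has integral zero on each level set of $q$. So $Z_{y,v_i}$ and its transpose produce divisors of degree zero on every component. Put
$$z_y=\prod_{v\ne v_1}Z_{y,v}\,t_\chi,\qquad D_y={}^{\rm t}Z_{y,v_1}\,t_{\chi^{-1}}.$$
Both have degree zero. Their supports are disjoint, since $\phi_p$ vanishes on $E_p$. Thus
$$a_Z=\sum_vZ(v),\qquad Z(v)(y):=\langle z_y,D_y\rangle_v .$$

**Proposition 3.3.1.** *There is $\Theta\in\mathbf M(1)$ with $\Lambda(\Theta)=0$ such that $\mathscr I'=2\sum_{v\nmid p}Z(v)+a_\Theta$.*

*Proof.* We transcribe the archimedean comparison, as is done in [I, §§7–8]. Let $I'(v)$ be the part of the Fourier expansion of $I'(0)$ in which the derivative falls on the Whittaker function at $v$.

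Consider a term (2.5). By incoherence, there is a finite place $v$ at which $c$ is not represented by $(\mathbf V_2,uq)$, and there $W_v$ vanishes for $\nu=\mathbf 1$. If $v|p$, the term vanishes for all $\xi$. Otherwise only the derivative of $W_v$ contributes. Now $W_v$ is a polynomial in $\nu(\varpi_v)$, and the corresponding term of $I(s)$ is obtained by substituting $q_v^{-s}$. Hence
$$\mathscr I'=\sum_{v\nmid p\infty}\frac{\ell(\varpi_v)}{-\log q_v}\,I'(v).\tag{3.4}$$

Let $i_v+j_v$ be the intersection pairing of admissible extensions, defined in [YZZ, §7.1]. It equals $m_v$ in degree zero. Moreover, as in [II, Appendix C],
$$m_v(z_y,D_y)=(i_v+j_v)(Z_yt_\chi,t_{\chi^{-1}}).$$
This is the projection formula. For $v\ne v_1$, the correspondences at $v_1$ are étale on the integral models and preserve the Hodge class. For $v=v_1$, they are finite flat on a smooth model.

We use the following result of [YZZ, §7.4], valid for $g\in\mathrm{GL}_2(\mathbf A^{S_1})$. Add to $I'(v)$ the series with coefficients $2(i_v+j_v)(Z_yt_\chi,t_{\chi^{-1}})\log q_v$.

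- If $v\notin S_1$, the sum is zero.
- If $v\in S_1$, it is the $(\chi,\chi^{-1})$-average of a theta series on the nearby definite quaternion algebra. Its Schwartz function is $\phi^v\otimes\phi_v'$, with $\phi_v'$ depending only on $\phi_v$ and $U_v$. By Tunnell–Saito, this average is orthogonal to $\sigma$.

That result is stated under an assumption at every nonsplit place, which our $\phi_{v'}$ does not satisfy for $v'|p$. However, in each of the three series the $y$-th coefficient only involves $\phi_{v'}$ on the set $uq(x)=y_{v'}$. So we may cut $\phi_{v'}$ down to the set where $v'(uq(x))=v'(y)$. By (b), it is then supported where $q(x)q(x_2)\ne0$.

Now translate by $\mathrm{diag}(1,e)$, with $e\in F_+^\times$ close to $1$ at $S_1$ and large at $p$. This only reindexes the coefficients, and $\phi_{v'}$ then satisfies [YZZ, Assumption 5.3]. The result thus applies with the nonsplit $v'|p$ added to $S_1$, and $\phi_v'$ is unchanged. Together with (3.4), it proves the proposition. ∎

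Fix a polynomial $\mathrm T_\pi$ in the $\mathrm T_v$, $v\notin S$, that acts on $H^1_{\rm dR}(X_U)\otimes\mathbf C_p$ as the projector onto the $\pi$-isotypic part. Then $\alpha(\mathrm T_\pi)=1$.

**Proposition 3.3.2.** *Let $v|p$, $y\in Y$ and $\epsilon>0$. There is a polynomial $\Delta$ in the $\mathrm U_b$, $b\in B_v^+$, with $\alpha(\Delta)=1$ and*
$$|(\Delta\mathrm T_\pi Z(v))(by)|_p=O(\epsilon^{v(b)})\qquad\text{as }v(b)\to\infty,$$
*uniformly in $b\in B^+$.*

The device of applying a polynomial in $\mathrm U_p$ goes back to [PR], and is also used in [II, Appendix C].

*Proof of Theorem 3.2.1, given Proposition 3.3.2.* We have
$$\mathscr I'=2a_Z+a_\Theta-2\sum_{v|p}Z(v).$$
Take $\epsilon<p^{-h}$. Let $\mathrm T$ be the product of $\mathrm T_\pi$ and the operators $\Delta$ attached to all $v|p$ and all the $y_i$ occurring in $\Lambda_0$. By uniformity, each estimate survives multiplication by the other $\Delta$'s. So the last sum contributes $O(p^{hn}\epsilon^n)$, which tends to $0$. By (2.4) and (3.2), the first two terms contribute $2c_\sigma\mathrm H(\mathbf f)$ for every $n$. ∎

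## 4. Local heights at $p$

In this section we prove Proposition 3.3.2. It suffices to treat one term of (3.1), since the field $K$ can be chosen independently of $b$. So we fix $\tau\colon\overline F\to\overline{\mathbf Q}_p$, inducing $v$ on $F$ and $w$ on $E$. Let $X$ be the analytic curve over $\mathbf C_p$ attached to $X_U$.

We drop the subscript $v$ from $\alpha,\beta,\varpi,\mathscr O$ and $|\cdot|$. By pulling back functions and divisors, we may shrink $U^v$ as needed.

### 4.1. The canonical locus

By [Car] (or [KM] for modular curves), a point of $X$ carries a $\varpi$-divisible $\mathscr O$-module $\mathscr G$ of dimension $1$ and height $2$, with a basis of $\mathscr G[\varpi^k]$. The group $\mathrm{GL}_2(F_v)$ acts on the tower by isogenies, and translations away from $v$ do not change these data.

Let $\mathrm{Ha}(\mathscr G)\in[0,1]$ be the truncated valuation of the Hasse invariant. Call an isogeny with kernel $\mathscr O/\varpi$ a *step*, and a sequence of steps without backtracking a *path*. A step is *canonical* if its kernel is the canonical subgroup. We use two facts from the theory of Katz and Lubin ([Kat, §3.10], [Kas]).

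- (K1) The dual of a non-canonical step $\mathscr G\to\mathscr G'$ is canonical, and $\mathrm{Ha}(\mathscr G')\le\mathrm{Ha}(\mathscr G)/q_v$.
- (K2) If $\mathscr G$ is supersingular, the path of canonical steps starting from $\mathscr G$ is finite. If $\mathscr G$ is ordinary, this path consists of the quotients by the connected subgroups $\mathscr G^0[\varpi^j]$.

The basis of $\mathscr G[\varpi^k]$ generates two cyclic subgroups $C_1,C_2$. They give a path of length $2k$ from the *rear* $\mathscr G/C_1$, through $\mathscr G$, to the *front* $\mathscr G/C_2$. The correspondence $\mathrm U_\varpi$ moves this path one step forward, in each of the $q_v$ possible ways.

Let $\mathrm{Ha}(x)$ be the Hasse valuation of the front. Let $X_\rho\subset X$ be the locus where $\mathrm{Ha}\le\rho$ and all the steps from the front to the rear are canonical. For small rational $\rho>0$, the following properties are standard ([Car, §§9–10], [Kas]).

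- (G1) $X_\rho$ is an affinoid, stable under $\mathrm{Gal}(\overline{\mathbf Q}_p/F_v)$ and under Hecke correspondences away from $v$. The affinoid $X_0$ comes by base change from an Igusa formal scheme, which is smooth and affine over $\widehat{\mathscr O}^{\rm ur}$. We denote its special fibre by $\overline X_0$.
- (G2) $X_\rho-X_0$ is a disjoint union of annuli, indexed by the finite set $\mathscr E$ of points at infinity of $\overline X_0$. On each annulus, $\mathrm{Ha}$ is proportional to the valuation of a coordinate. In particular, the components of $X_\rho$ are simply connected.
- (G3) For $b\in B_v^+$, the correspondence $\mathrm U_b$ on $X_\rho$ is the inverse of a finite flat map $\mathrm{Fr}_b\colon X_{\rho|b|}\to X_\rho$ of degree $|b|^{-1}$. This map multiplies $\mathrm{Ha}$ by $|b|^{-1}$ and permutes $\mathscr E$. It extends to the formal scheme, with purely inseparable reduction.
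- (G4) (Congruence relation.) An element of the Weil group of $F_v$ with image $\mathrm{rec}(b)^{-1}$ acts on $\overline X_0(\overline{\mathbf F}_p)$ and on $\mathscr E$ as $\mathrm{Fr}_b$.

The normalisation in (G4) is fixed by ours: at a CM point of $X_0$ whose CM algebra at $v$ is diagonal, it is the law $\mathrm{rec}(t)[x]=[tx]$.

Correspondences act on functions by $(\mathrm Tg)(x)=g(\mathrm Tx)$, and similarly on differentials. Thus $\mathrm U_b$ is the trace along $\mathrm{Fr}_b$.

**Lemma 4.1.1.** *Let $t\in E_{\mathbf A^\infty}^\times$, and let $\rho>0$ be small. Then $[t]\notin X_\rho$, whereas $\mathrm U_\varpi^s[t]$ is supported in $X_\rho$ for all large $s$.*

*Proof.* Suppose that the module $\mathscr G$ at $[t]$ is ordinary. Since $[t]$ is fixed by $E^\times$, the connected part of $\mathscr G$ defines an $E_v$-stable line. By (c), neither $C_1$ nor $C_2$ is connected. So $[t]\notin X_0$, which is also clear if $\mathscr G$ is supersingular. This gives the first assertion.

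The points of $\mathrm U_\varpi^s[t]$ correspond to the paths of length $k+s$ that extend $\mathscr G\to\mathscr G/C_2$. By (K2) and the above, such a path begins with a bounded number of canonical steps. After one non-canonical step, all later steps are non-canonical, because by (K1) the canonical one would backtrack. So for large $s$ the last $2k$ steps have canonical duals, and $\mathrm{Ha}$ tends to $0$. ∎

**Lemma 4.1.2.** *For each $\epsilon>0$ there is a polynomial $\Delta_\epsilon$ in $\mathrm U_\varpi$ with $\alpha(\Delta_\epsilon)\ne0$, such that $\|\mathrm U_\varpi^s\Delta_\epsilon f\|=O(\epsilon^s)$ for every analytic function $f$ on $X_\rho$.*

*Proof.* The operator $\mathrm U_\varpi$ factors through restriction to $X_{\rho/q_v}$, so it is compact. The trace of a purely inseparable map of degree $q_v$ is zero. By (G3), $\mathrm U_\varpi$ therefore has norm at most $|\tau(\varpi)|_p$ on functions on $X_0$.

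Restriction to $X_0$ is injective, so all eigenvalues on $X_\rho$ have absolute value at most $|\tau(\varpi)|_p$. Since $h_v<1$, none of them equals $\alpha(\varpi)$. By Riesz theory [Ser], we may take for $\Delta_\epsilon$ the characteristic polynomial of $\mathrm U_\varpi$ on the finite-dimensional summand where the eigenvalues have absolute value at least $\epsilon$. ∎

### 4.2. Differentials and their primitives

Let $\mathscr H=\varinjlim_{\rho\to0}H^1_{\rm dR}(X_\rho)$, the rigid cohomology of $\overline X_0$. Let $\mathscr H^{\log}$ be the span of the classes $d\log u$, for $u$ invertible on some $X_\rho$. Taking residues along the annuli gives a map $\mathrm{res}\colon\mathscr H\to\mathbf C_p^{\mathscr E}$. The operator $\mathrm U_b$ preserves $\mathscr H^{\log}$, and acts on residues by $c\mapsto c\circ\mathrm{Fr}_b^{-1}$.

**Lemma 4.2.1.**

1. *The map $\mathrm{res}$ is injective on $\mathscr H^{\log}$.*
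2. *Let $\vartheta$ be a differential of the third kind whose residue divisor $D$ is supported in $X(\overline{\mathbf Q}_p)-X_0$. Then the class $\{D\}:=\vartheta-\Psi(\vartheta)\in\mathscr H$ depends only on $D$ and lies in $\mathscr H^{\log}$. For $\varsigma\in\mathrm{Gal}(\overline{\mathbf Q}_p/F_v)$, acting on the points of $D$ but not on its coefficients,*
$$\mathrm{res}\{\varsigma D\}\circ\varsigma=\mathrm{res}\{D\}.$$

*Proof.* (1) After scaling on each component, $u$ reduces to a unit on $\overline X_0$. Its orders at the points of $\mathscr E$ are the residues of $d\log u$. If they vanish, then on each component $u$ is a constant times a function congruent to $1$, so $d\log u$ is exact. As the residues are integers, injectivity extends to the $\mathbf C_p$-span.

(2) The class depends only on $D$, because $\Psi$ is the identity on holomorphic forms. So we may assume that $D$ has integer coefficients and that $\vartheta$ is defined over a finite extension of $\mathbf Q_p$.

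Then $\vartheta$ defines a line bundle with connection, that is, a point of the universal vector extension. Over a local field this group is an extension of a compact group by a vector group. So for a suitable $N\ge1$, the point defined by $N\vartheta$ is $\exp(\theta)$, with $\theta=N\Psi(\vartheta)$ as small as we like.

Take a finite affinoid cover of $X$ whose first member is $X_\rho$. Represent $\theta$ by a Čech cocycle $(\theta_i,f_{ij})$ with the $f_{ij}$ small. Then $\exp(\theta)$ is obtained by gluing the connections $d+\theta_i$ along the functions $\exp f_{ij}$. Comparing the two trivialisations over $X_\rho$ gives
$$N\vartheta=\theta_1+d\log u$$
for a unit $u$. So $\{D\}\in\mathscr H^{\log}$, and its residues are rational numbers. The last assertion follows by transport of structure. ∎

**Lemma 4.2.2.** *For $f\in\pi^U$ and $b\in B_v^+$, the operator $\mathrm U_b-\beta(b)$ kills the image of $f^*W_\tau$ in $\mathscr H$.*

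*Proof.* We may assume that $f$ is an $F$-morphism $X_U\to A$.

Suppose first that $A$ has potentially multiplicative reduction. Then $W_\tau$ is the part of weight zero, which becomes exact on the uniformising torus [CI]. By (G2), $f|_{X_\rho}$ lifts to that torus. So the image is zero.

Otherwise, $f$ reduces to a map from $\overline X_0$ to the good reduction $\overline A$. An element of the Weil group with image $\mathrm{rec}(b)^{-1}$ acts on $\overline A(\overline{\mathbf F}_p)$ through an endomorphism. Pull-back by this endomorphism is the action of $\mathrm{rec}(b)$ on $H^1_{\rm dR}(A)=H^1_{\rm rig}(\overline A)$.

By (G4) and functoriality, $\mathrm{Fr}_b^*$ thus acts on the image of $f^*W_\tau$ by $\beta(b)^{-1}|b|^{-1}$. We conclude from $\mathrm U_b\mathrm{Fr}_b^*=|b|^{-1}$. ∎

Let $\vartheta$ be a differential of the third kind. On each component of $X$ it is the pull-back of an invariant differential on a generalised Jacobian $\mathbf J$. An *abelian primitive* of $\vartheta$ is a function which, on each component and up to a constant, is the pull-back of a homomorphism $\mathbf J(\overline{\mathbf Q}_p)\to\mathbf C_p$ that is locally analytic over each finite extension of $\mathbf Q_p$, with this differential.

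Abelian integrals are of this form, and Néron functions are abelian primitives of $0$. The notion is stable under linear combinations and correspondences.

Let $\mathscr T_0$ be the span of the characteristic functions of the components of $X_0$ and of the annuli. Let $\mathscr T_1$ be the span of the functions $\mathrm{Ha}\cdot\mathbf 1_e$, for $e\in\mathscr E$.

**Lemma 4.2.3.** *Let $g$ be an abelian primitive of $\vartheta$, for a modulus disjoint from $X_0$. If $\vartheta=0$ in $\mathscr H$, then for small $\rho$ the restriction of $g$ to $X_\rho$ is the sum of an analytic function and an element of $\mathscr T_0+\mathscr T_1$.*

*Proof.* We adapt the comparison of integrals in [KRZ, §3]. Write $\vartheta=df$ on $X_\rho$.

Let $\widetilde{\mathbf J}$ be the pull-back of $\mathbf J$ along the Raynaud uniformisation of the Jacobian. It is an extension of an abelian variety $A'$ with good reduction by a torus [BL]. The characters of the torus define a valuation map $\mathrm{trop}\colon\widetilde{\mathbf J}(\overline{\mathbf Q}_p)\to\mathbf Q^j$, whose kernel is a union of compact groups.

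Since $\widetilde{\mathbf J}$ is simply connected, Berkovich's integration theory [Ber] gives a primitive of the invariant differential, vanishing at the origin. By functoriality it is a homomorphism. It differs from the homomorphism defining $g$ by a locally constant one. The latter kills compact subgroups, so it is a linear function of $\mathrm{trop}$.

By (G2), the map from a component of $X_\rho$ to $\mathbf J$ lifts to $\widetilde{\mathbf J}$. After decreasing $\rho$, the Berkovich primitive pulls back to $f$ plus a constant.

It remains to consider $\mathrm{trop}$. Each annulus maps to a single residue class of $A'$, since the reduction of $A'$ contains no rational curve. So on each annulus, and on each small formal open subset of $X_0$, the coordinates of $\mathrm{trop}$ are valuations of invertible functions. They are therefore constant on the components of $X_0$, and affine in $\mathrm{Ha}$ on the annuli. ∎

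### 4.3. Decay of local heights

*Proof of Proposition 3.3.2.* The divisor $D_y$ depends only on $y_{v_1}$. Put $g=\mathrm T_\pi g_{D_y}$. By (3.3) and the recursion for spherical Hecke operators, the term to be estimated is $(\Delta g)(z_{by})$, where $z_{by}=\mathrm U_bz_y$.

The function $g$ is an abelian primitive of a differential $\vartheta$ with $\Psi(\vartheta)\in\sum_ff^*W_\tau$. Its residue divisor $D$ is a multiple of ${}^{\rm t}\mathrm T_\pi D_y$. The modulus consists of translates of points $[t]$ by elements away from $v$, so it avoids $X_\rho$ by Lemma 4.1.1.

*The operators.* As $\chi$ is not exceptional, there is a nonzero $t_0\in\mathscr O_{E,w}$ with $\chi(t_0)\alpha(\mathrm Nt_0)\ne1$. Choose $b'\in B_v^+$ with $\alpha(b')\ne\beta(b')$. Choose $m\ge1$ such that $\mathrm{Fr}_\varpi^m$ fixes $\mathscr E$ and the components of $X_0$. Put
$$\Delta_0=\mathrm U_{\mathrm Nt_0}-\chi(t_0)^{-1},\qquad\Delta_1=\mathrm U_{b'}-\beta(b'),\qquad\Delta_2=\mathrm U_\varpi^m-q_v^m.$$
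Then $\alpha(\Delta_i)\ne0$ for each $i$. For $i=2$ this follows from the complex absolute value of $\alpha(\varpi)$.

Let $\varsigma$ be an element of the Weil group of $E_w$ with image $\mathrm{rec}(t_0)$. The reciprocity law gives
$$\varsigma z_{by}=\chi(t_0)^{-1}z_{by},\qquad\varsigma D=\chi(t_0)D.\tag{4.1}$$
By (G4), $\varsigma$ acts on $\mathscr E$ as $\mathrm{Fr}_{\mathrm Nt_0}^{-1}$.

*The class of the differential.* By Lemma 4.2.1(2) and (4.1),
$$\mathrm U_{\mathrm Nt_0}\mathrm{res}\{D\}=\mathrm{res}\{D\}\circ\varsigma=\chi(t_0)^{-1}\mathrm{res}\{D\}.$$
So $\Delta_0\{D\}=0$ by Lemma 4.2.1(1). By Lemma 4.2.2, $\Delta_1\Psi(\vartheta)=0$ in $\mathscr H$. Hence $\Delta_0\Delta_1\vartheta=0$ in $\mathscr H$.

The $\mathrm U_b$ preserve $X_\rho$, so the modulus of $\Delta_0\Delta_1g$ still avoids $X_\rho$. By Lemma 4.2.3, for a small $\rho$ which we now fix,
$$\Delta_0\Delta_1g=f+\kappa_0+\kappa_1\quad\text{on }X_\rho,$$
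with $f$ analytic and $\kappa_i\in\mathscr T_i$.

*The piecewise linear terms.* By (G3), $\Delta_2\kappa_0=0$. By (G3) and (G4), $\mathrm U_{\mathrm Nt_0}\kappa_1=\kappa_1\circ\varsigma$. So by (4.1), $\Delta_0\kappa_1$ vanishes on every divisor $z_{by}$ supported in $X_\rho$.

*The analytic term.* By Lemma 4.1.1 and (G1), there is $s_0$ such that $z_{by}$ is supported in $X_\rho$ whenever $v(b)\ge s_0$. The coefficients of $z_{by}$ are $p$-adically bounded independently of $b$, because the $\mathrm U_b$ have integer coefficients.

Let $\Delta=\Delta_\epsilon\Delta_2\Delta_0^2\Delta_1$, with $\Delta_\epsilon$ as in Lemma 4.1.2. Write $b=\varpi^sb''$ with $v(b'')=s_0$. Then
$$(\Delta g)(z_{by})=(\mathrm U_\varpi^s\Delta_\epsilon\Delta_2\Delta_0f)(z_{b''y}).$$
This has absolute value $O(\epsilon^s)$, uniformly in $b''$. It remains to take the product of these operators over the finitely many $\tau$, and to rescale it so that $\alpha(\Delta)=1$. ∎

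**Summary.** Propositions 3.3.1 and 3.3.2 give the kernel identity for every non-critical refinement. When $h<1$, Lemma 3.2.2 turns it into Theorem B, whose ordinary case gives Theorem C.

## Appendix A. Local integrals

### A.1. Away from $p$

**Lemma A.1.1.** *Let $v\nmid p\infty$. Then $P_v(\xi)$ is a rational function of the $\xi_w(\varpi_w)$, $w|v$, regular at unitary $\xi_v$. If $v\notin S$, it equals $L(1/2,\sigma_{E,v}\otimes\chi_v\xi_v)/L(1,\eta_v\nu_v)$.*

*Proof.* Use the Iwasawa decomposition and put $z=t^{-1}$. Then $P_v(\xi)$ is a finite sum of integrals over $z\in E_v^\times$. Each integrand is a product of a character, a Schwartz function on $E_v$, and a Kirillov function evaluated at $q(z)$. By the asymptotics of Kirillov functions, these integrals are sums of geometric series and their derivatives, convergent for unitary $\xi_v$.

For the second assertion, write $\xi_v=\xi_0\,|q(\cdot)|^{s/2}$ with $\xi_0$ trivial on $F_v^\times$. Then $\delta_{\nu,v}=\delta^s|\det|^{-s/2}$, and $P_v(\xi)$ is the integral $P_v(s)$ for the character $\chi_v\xi_0$. Its value is the unramified computation of [YZZ, Chapter 2]. ∎

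### A.2. At $p$

**Proposition A.2.1.** *Let $v|p$. There is a constant $C_v\ne0$ such that, for every $\xi$ and for $\varphi_v=\varphi_{v,n}$ with $n$ large,*
$$P_v(\xi)=C_v\prod_{w|v}\gamma(1,\chi_w\xi_w\cdot\alpha_v\circ\mathrm N,\psi_v\circ\mathrm{Tr})^{-1}.$$

*Proof.* We drop the subscript $v$, and write $\doteq$ for equality up to a nonzero constant independent of $\xi$. Put $\varrho=\chi\xi\cdot\alpha\circ q$ and
$$\Phi(g)=\delta_\nu(g)\int_{E^\times}\chi\xi(t)\,r(g)\phi_\xi(t^{-1},q(t))\,d^\times t .$$
Then $\Phi(n(b)g)=\psi(b)\Phi(g)$, and $\Phi$ is right invariant under $n^-(\varpi^n\mathscr O)$ for large $n$.

Insert the Jacquet integral $W_\varphi(g)=\int\varphi_n(\mathsf w^{-1}n(b)g)\psi(b)\,db$ and unfold. This gives
$$P(\xi)\doteq\int_{F^\times\backslash\mathrm{GL}_2(F)}\varphi_n(g)\Phi(\mathsf wg)\,dg\doteq\int_{F^\times}\int_F\beta(a)|a|\,\Phi(\mathrm{diag}(1,a)\,\mathsf w\,n(x))\,dx\,d^\times a .$$
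Substitute $t=az$ and $u=aq(z)$. Then
$$r(\mathrm{diag}(1,a)\mathsf wn(x))\phi_\xi(t^{-1},q(t))=|a|^{-1}\int_{\mathbf B}\phi_\xi(y,u)\,\psi(xuq(y))\,\psi(\mathrm{Tr}(y_1z))\,dy .$$
This vanishes unless $u\in1+\varpi^k\mathscr O$. For such $u$, condition (a) gives
$$\beta(a)\,\nu(-a)^{-1}\chi\xi(az)=\nu(-1)\varrho(z)|q(z)|.$$
Therefore
$$P(\xi)\doteq\nu(-1)\int_{E^\times}\varrho(z)|q(z)|\,\widehat{\xi\Upsilon}(z)\,d^\times z,$$
where
$$\Upsilon(y_1)=\int_F\int_{\mathbf V_2}\phi(y_1+y_2,1)\,\psi(xq(y_1+y_2))\,dy_2\,dx .$$

The variables $x$ and $u$ range over compact sets, and the complex absolute value of $\varrho$ is $1$ or $|q|^{-1/2}$. So the unfolded integral converges absolutely, which justifies these steps.

By Fourier inversion, $\Upsilon(y_1)$ is the volume of the part of the conic $q(y_2)=-q(y_1)$ on which $\phi(y_1+y_2,1)=1$. It is a non-negative, locally constant, compactly supported function on $E^\times$, positive at $x_1^\circ$. Tate's functional equation now gives
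$$P(\xi)\doteq\nu(-1)\varrho(-1)\prod_{w|v}\gamma(1,\varrho_w,\psi\circ\mathrm{Tr})^{-1}\int_{E^\times}\frac{\Upsilon(y_1)}{\chi(y_1)\alpha(q(y_1))}\,d^\times y_1 .$$
Here $\nu(-1)\varrho(-1)=\chi(-1)$. The last integral is independent of $\xi$, and it is nonzero by (b). ∎
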